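\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate,1]{label=(\arabic*)}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dist}{dist}

\title{The optimal constant of the Kunze--Stein convolution inequality for the Lorentz groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a connected Lie group with finite center which is locally isomorphic to $SO(n,1)$, such as $SL_2(\R)$ or $SL_2(\C)$. We consider the optimal constant
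\[
Y(q,p,p;G):=\sup\{\|\phi_1*\phi_2\|_p \mid \|\phi_1\|_q=\|\phi_2\|_p=1\}
\]
of the Kunze--Stein inequality, where $1<p<\infty$ and $1\le q<\min\{p,p'\}$. We prove that $Y(q,p,p;G)=\|\Xi_p\|_{q'}$, where $\Xi_p$ is a spherical function and $\Xi_2$ is the Harish-Chandra function. For $q>1$ we also find all nonnegative extremal kernels. The proof rests on a rearrangement inequality of Riesz--Sobolev type, with constant $1$, for one function on $G$ and two functions on hyperbolic space. This inequality also gives the optimal constant at the Lorentz space endpoint, and it shows that $\Xi_2$ has the largest $L^s$-norm among all normalized tempered matrix coefficients.
\end{abstract}

\section{Introduction}

The optimal constant of Young's convolution inequality on a semisimple Lie group with finite center was bounded from above by Satomi \cite{Sat23}, and Wu--Yang \cite{WY26} recently showed that this bound is the exact value. These groups also satisfy convolution inequalities which have no Euclidean counterpart. Kunze--Stein \cite{KS60} discovered them on $SL_2(\R)$ in 1960. In this paper we determine the optimal constant of the Kunze--Stein inequality and its extremal kernels for $SL_2(\R)$ and for all Lorentz groups (Theorem \ref{thm:main}). We deduce this from two exact rearrangement inequalities (Theorems \ref{thm:norm} and \ref{thm:Riesz}).

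Throughout, $n\ge2$, $m:=n-1$, and $G$ is a connected Lie group with finite center and Lie algebra $\mathfrak{so}(n,1)$. It acts on the $n$-dimensional hyperbolic space $X$ of curvature $-1$. We fix $o\in X$, denote its stabilizer by $K$, and put $r(g):=\dist(o,go)$. The group $G$ is unimodular, and we normalize its Haar measure so that $g\mapsto go$ carries it to the Riemannian volume of $X$. The measure of a subset of $G$, $X$ or $\R^m$ is written $|\cdot|$, the conjugate exponent of $p$ is written $p'$, and
\[
\phi_1*\phi_2(g'):=\int_G\phi_1(g)\phi_2(g^{-1}g')\,dg .
\]

\begin{definition}
For $1\le p_1,p_2,p\le\infty$ and a measurable function $\phi\ge0$ on $G$, let
\begin{align*}
Y(p_1,p_2,p;G)&:=\sup\{\|\phi_1*\phi_2\|_p\mid \phi_1,\phi_2\ge0,\ \|\phi_1\|_{p_1}=\|\phi_2\|_{p_2}=1\},\\
C_p(\phi)&:=\sup\{\|\phi*\phi_2\|_p\mid \phi_2\ge0,\ \|\phi_2\|_p=1\}.
\end{align*}
\end{definition}

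Allowing complex $\phi_1,\phi_2$ does not change these numbers, and the same definition applies to any unimodular group.

Let $dy$ be the $K$-invariant probability measure on the boundary sphere $\partial X$. The Poisson kernel is $P(x,y):=(\cosh r-\sinh r\cos\psi)^{-m}$, where $r=\dist(o,x)$ and $\psi$ is the angle at $o$ between $x\in X$ and $y\in\partial X$. The spherical function
\[
\Xi_p(g):=\int_{\partial X}P(go,y)^{1/p}\,dy
\]
depends only on $r(g)$, and $\Xi_2$ is the Harish-Chandra function. We can now state our main result.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $1\le q\le\infty$.
\begin{enumerate}
\item One has
\[
Y(q,p,p;G)=Y(p,q,p;G)=Y(p,p',q';G)=\|\Xi_p\|_{q'} ,
\]
and this number is finite if and only if $q<\min\{p,p'\}$.
\item Let $1<q<\min\{p,p'\}$. A nonnegative $\phi\in L^q(G)$ satisfies $C_p(\phi)=\|\Xi_p\|_{q'}\|\phi\|_q$ if and only if $\phi(g)=a\,\Xi_p(g_1gg_2)^{q'-1}$ almost everywhere for some $a\ge0$ and $g_1,g_2\in G$.
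\end{enumerate}
\end{theorem}

We are not aware of an earlier determination of this constant for any noncompact semisimple group and any $1<q<\min\{p,p'\}$. For $SL_2(\R)$ the original inequality of Kunze--Stein takes the optimal form
\[
\|\phi_1*\phi_2\|_2\le\Bigl(2\pi\int_1^\infty P_{-1/2}(x)^{q'}dx\Bigr)^{1/q'}\|\phi_1\|_q\|\phi_2\|_2\qquad(1<q<2),
\]
where $P_{-1/2}$ is the Legendre function. For $SL_2(\C)$ we have $\Xi_2=r/\sinh r$, so that, for instance,
\[
Y(\tfrac32,2,2;SL_2(\C))=\Bigl(\frac{\pi^5}{2}\Bigr)^{1/3},\qquad
Y(\tfrac43,2,2;SL_2(\C))=\Bigl(\frac{2\pi^5}{15}\Bigr)^{1/4}.
\]

For measurable sets $A\subset G$ and $E\subset X$, let $A^*=\{g\mid r(g)<R\}$ and $E^*=\{x\mid\dist(o,x)<R'\}$, where $R,R'\in[0,\infty]$ are chosen so that $|A^*|=|A|$ and $|E^*|=|E|$. The symmetric decreasing rearrangement of a function $f\ge0$ on $G$ or $X$ is $f^*:=\int_0^\infty1_{\{f>t\}^*}\,dt$. Theorem \ref{thm:main} comes from the fact that rearranging a kernel never decreases its operator norm.

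\begin{theorem}\label{thm:norm}
For $1<p<\infty$ and every measurable $\phi\ge0$ on $G$,
\[
C_p(\phi)\le C_p(\phi^*)=\int_G\phi^*(g)\,\Xi_p(g)\,dg .
\]
\end{theorem}

Theorem \ref{thm:norm} is in turn a limiting case of the next inequality, whose proof takes up most of the paper.

\begin{theorem}\label{thm:Riesz}
For all measurable $\phi\ge0$ on $G$ and $f_1,f_2\ge0$ on $X$,
\[
\int_G\int_X\phi(g)f_1(g^{-1}x)f_2(x)\,dx\,dg\le\int_G\int_X\phi^*(g)f_1^*(g^{-1}x)f_2^*(x)\,dx\,dg .
\]
\end{theorem}

Theorem \ref{thm:norm} also settles the endpoint $q=p<2$, where $L^q$ has to be replaced by a Lorentz space. Let $\sigma_m$ be the area of the unit sphere $S^m$, and put $\|\phi\|_{p,1}:=p\int_0^\infty|\{|\phi|>t\}|^{1/p}dt$.

\begin{corollary}\label{cor:endpoint}
For $1<p<2$ the inequality
\[
\|\phi_1*\phi_2\|_p\le\Bigl(\frac{\sigma_m}{2^m m}\Bigr)^{1/p'}\frac{\Gamma(m)\,\Gamma(m/p-m/2)}{\Gamma(m/2)\,\Gamma(m/p)}\,\|\phi_1\|_{p,1}\|\phi_2\|_p
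\]
holds on $G$, and its constant is optimal.
\end{corollary}

A unitary representation is called tempered if it is weakly contained in the regular representation.

\begin{corollary}\label{cor:tempered}
Let $\xi_1,\xi_2$ be unit vectors in a tempered representation $\pi$ of $G$. For every convex $\Phi\colon[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$,
\[
\int_G\Phi(|\langle\pi(g)\xi_1,\xi_2\rangle|)\,dg\le\int_G\Phi(\Xi_2(g))\,dg .
\]
Equality holds for $\xi_1=\xi_2=1$ in the quasi-regular representation on $L^2(\partial X)$.
\end{corollary}

The paper is arranged as follows. Section \ref{sec:known} places these statements among earlier results and records the two rearrangement inequalities that we quote. Section \ref{sec:boundary} transfers inequalities from $X$ to $\partial X$. Theorem \ref{thm:Riesz} is proved in Section \ref{sec:Riesz}, Theorems \ref{thm:main} and \ref{thm:norm} in Section \ref{sec:main}, and the corollaries in Section \ref{sec:cor}.

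\section{Comparison with earlier results}\label{sec:known}

We first discuss optimal constants (Subsection \ref{subsec:known-constant}) and then rearrangement inequalities (Subsection \ref{subsec:known-rearr}).

\subsection{Comparison with Theorem \ref{thm:main} and the corollaries}\label{subsec:known-constant}

The number $Y(p_1,p_2,p;G)$ is the norm of the trilinear form $\phi_1*\phi_2*\phi_3(e)$ on $L^{p_1}\times L^{p_2}\times L^{p'}$. This form is invariant under cyclic permutations, and inversion reverses its order. Hence
\begin{equation}\label{eq:symmetry}
Y(p_1,p_2,p;G)\text{ is a symmetric function of }(p_1,p_2,p').
\end{equation}
The usual tests with concentrated functions and with sums of distant translates show that it is infinite unless $(1/p_1,1/p_2,1/p')$ lies in the tetrahedron with vertices $(1,1,0)$, $(1,0,1)$, $(0,1,1)$ and $(1/2,1/2,1/2)$. The face spanned by the first three vertices corresponds to Young's inequality. On this face the constant of $\R$ was found by Beckner \cite{Bec75} and Brascamp--Lieb \cite{BL76}, and that of $G$ is as follows.

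\begin{fact}[Satomi {\cite[Corollary 1.3]{Sat23}}, Wu--Yang {\cite[Theorem 1.2]{WY26}}]\label{fact:Young}
If $1/p_1+1/p_2=1+1/p$, then $Y(p_1,p_2,p;G)=Y(p_1,p_2,p;\R)^n$.
\end{fact}

Satomi obtained the upper bound by comparing $G$ with a closed solvable subgroup. Wu--Yang proved the equality and its analogue for all second countable locally compact groups. Such a comparison gives nothing on the other three faces, because there the constant of the solvable subgroup is infinite. Its finiteness for $G$ is the Kunze--Stein phenomenon.

\begin{fact}[Kunze--Stein \cite{KS60}, Cowling \cite{Cow78}]
Every connected semisimple Lie group $G'$ with finite center satisfies $Y(q,2,2;G')<\infty$ for $1\le q<2$.
\end{fact}

Theorem \ref{thm:main} gives the constant on these three faces. Together with Fact \ref{fact:Young}, it determines $Y(p_1,p_2,p;G)$ on the whole boundary of the tetrahedron (Table \ref{tab:faces}). By Minkowski's integral inequality $Y$ is multiplicative under direct products, so products of Lorentz groups are covered too. We do not determine the constant in the interior of the tetrahedron, and our proof does not apply to the other simple Lie groups.

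\begin{table}[ht]
\centering
\caption{The optimal constant on the four faces}\label{tab:faces}
\vspace{6pt}
\begin{tabular}{c|c|c}
Face & $Y(p_1,p_2,p;G)$ & Reference\\ \hline\hline
$1/p_1+1/p_2=1+1/p$ & $Y(p_1,p_2,p;\R)^n$ & Fact \ref{fact:Young}\\ \hline
$p_2=p$ & $\|\Xi_p\|_{p_1'}$ & Theorem \ref{thm:main}\\ \hline
$p_1=p$ & $\|\Xi_p\|_{p_2'}$ & Theorem \ref{thm:main}\\ \hline
$p_2=p_1'$ & $\|\Xi_{p_1}\|_p$ & Theorem \ref{thm:main}
\end{tabular}
\end{table}

The lower bound in Theorem \ref{thm:main} goes back to Herz \cite{Her70}, who showed that $C_p(\phi)=\int\phi\,\Xi_p$ for $K$-bi-invariant $\phi\ge0$. The new assertion is that no other kernel does better.

With an unspecified constant, Corollary \ref{cor:endpoint} is due to Cowling--Meda--Setti for all groups of real rank one (see \cite{Cow97}). Ionescu \cite{Ion00} found the corresponding endpoint estimate for $p=2$. Corollary \ref{cor:tempered} may be compared with the pointwise bound of Cowling--Haagerup--Howe \cite{CHH88}, which requires $K$-finite vectors and has a constant depending on their $K$-types; see \cite{BCNT22} for both kinds of estimates. It also resembles the Wehrl-type inequality of Kulikov \cite{Kul22} for Bergman spaces, in which one of the two vectors is a fixed lowest weight vector.

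\subsection{Comparison with Theorems \ref{thm:norm} and \ref{thm:Riesz}}\label{subsec:known-rearr}

Ionescu \cite{Ion00,Ion05} proved rearrangement estimates on groups of real rank one which hold up to multiplicative constants. The following two exact inequalities are classical, and both enter our proof.

\begin{fact}[Riesz--Sobolev, see {\cite[Theorem 3.7]{LL01}}]\label{fact:RS}
For $A,E,D\subset\R^m$ of finite measure, the integral $\int_A|(E+b)\cap D|\,db$ does not decrease when the three sets are replaced by balls of the same measures centered at $0$.
\end{fact}

\begin{fact}[Beckner \cite{Bec93}, after Baernstein--Taylor \cite{BT76}; see {\cite[Section 7.6]{Bae19}}]\label{fact:BT}
For $D,D'\subset X$ of finite measure and $\rho>0$, the measure of $\{(x,x')\in D\times D'\mid\dist(x,x')<\rho\}$ does not decrease when $D,D'$ are replaced by $D^*,D'^*$.
\end{fact}

Fact \ref{fact:BT} is the case of Theorem \ref{thm:Riesz} in which $f_1=f_1^*$. It is proved by reflections, using that the kernel is a function of $\dist(x,x')$. The kernel that $\phi$ defines on $X\times X$ does not have this form, even if $\phi=\phi^*$, and we argue differently.

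We decompose $G$ into cosets of the Iwasawa subgroup $AN$, as in \cite{Sat23,JTZ23,WY26}. On each coset we apply Fact \ref{fact:RS} to horospheres, which we label by the volume lying below them. This monotone change of variables is that of Henstock--Macbeath \cite{HM53}; it was used for Young's inequality by Barthe \cite{Bar98} and on a semisimple group by Jing--Tran \cite{JT26}. The main new step is the construction of a potential function (Lemma \ref{lem:potential}) for which the resulting bound is exact for balls and has a monotone weight. On a single coset this bound is not maximized by balls. Its average over all cosets is, by the monotonicity and Fact \ref{fact:BT}.

\section{Passage to the boundary}\label{sec:boundary}

The lemma of this section turns a rearrangement inequality on $X$ into one on $\partial X$. It will be applied once to Fact \ref{fact:BT} and once to Theorem \ref{thm:Riesz}.

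For $\mu\in L^1(\partial X)$ put $\overline\mu:=\int\mu\,dy$, which we also regard as a constant function. The image of $\mu\,dy$ under $g\in G$ has the density
\[
(g\mu)(y):=P(go,y)\,\mu(g^{-1}y).
\]
Let $x(r,y)$ be the point at distance $r$ from $o$ on the ray towards $y$. In these coordinates the volume is $\sigma_m\sinh^mr\,dr\,dy$. Hence the ball $B(r)$ of radius $r$ about $o$ satisfies
\begin{equation}\label{eq:volume}
|B(r)|\le\gamma e^{mr},\qquad \lim_{r\to\infty}e^{-mr}|B(r)|=\gamma,\qquad\gamma:=\frac{\sigma_m}{2^mm}.
\end{equation}
If $g$ is fixed and $g^{-1}x(r,y)=x(\tilde r,\tilde y)$, then the law of cosines and the continuity of $g$ on $X\cup\partial X$ give
\begin{equation}\label{eq:Busemann}
e^{m(r-\tilde r)}\to P(go,y),\qquad \tilde y\to g^{-1}y\qquad(r\to\infty)
\end{equation}
uniformly in $y$. For $A\subset G$, $E,D\subset X$ and nonnegative $\mu,\nu\in L^1(\partial X)$ we put
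\[
T(A,E,D):=\int_A|gE\cap D|\,dg,\qquad T_\partial(A,\mu,\nu):=\int_A\int_{\partial X}\min\{g\mu,\nu\}\,dy\,dg .
\]

\begin{lemma}\label{lem:limit}
Let $A\subset G$ have finite measure.
\begin{enumerate}
\item Suppose that $T(A,E,D)\le T(A^*,E^*,D^*)$ for all bounded Borel sets $E,D\subset X$. Then $T_\partial(A,\mu,\nu)\le T_\partial(A^*,\overline\mu,\overline\nu)$ for all nonnegative $\mu,\nu\in L^1(\partial X)$.
\item If the hypothesis of (1) holds whenever $E$ is a ball about $o$, then the conclusion holds whenever $\mu$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of the conclusion are continuous in $\mu,\nu\in L^1$, so we may assume that $\mu$ and $\nu$ are positive and continuous. For large $\lambda$ let
\[
\Omega_\lambda(\mu):=\{x(r,y)\mid e^{mr}<\lambda\mu(y)\}.
\]
This is a ball about $o$ if $\mu$ is constant, so the following argument proves both assertions.

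By \eqref{eq:volume}, the ratio $|\Omega_\lambda(\mu)|/(\gamma\lambda)$ is at most $\overline\mu$ and tends to $\overline\mu$. Given $g$ and $0<\varepsilon<1$, it follows from \eqref{eq:Busemann} that the inclusions
\[
\Omega_\lambda((1-\varepsilon)g\mu)\subset g\Omega_\lambda(\mu)\subset\Omega_\lambda((1+\varepsilon)g\mu)
\]
hold outside a compact set independent of $\lambda$. Since $\Omega_\lambda$ takes minima to intersections, we obtain
\[
\frac{|g\Omega_\lambda(\mu)\cap\Omega_\lambda(\nu)|}{\gamma\lambda}\to\int_{\partial X}\min\{g\mu,\nu\}\,dy .
\]
By bounded convergence, $T(A,\Omega_\lambda(\mu),\Omega_\lambda(\nu))/(\gamma\lambda)$ tends to $T_\partial(A,\mu,\nu)$, and likewise for $A^*$. For large $\lambda$ we have $\Omega_\lambda(\mu)^*\subset\Omega_\lambda(\overline\mu+\varepsilon)$ and $\Omega_\lambda(\nu)^*\subset\Omega_\lambda(\overline\nu+\varepsilon)$. The hypothesis therefore yields $T_\partial(A,\mu,\nu)\le T_\partial(A^*,\overline\mu+\varepsilon,\overline\nu+\varepsilon)$, and we let $\varepsilon\to0$.
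\end{proof}

\begin{example}\label{ex:one-sided}
Let $D\subset X$ have finite measure and let $A:=\{g\mid go\in D\}$. Then $T(A,B(\rho),D')$ is the quantity in Fact \ref{fact:BT}. Lemma \ref{lem:limit} (2) with $\mu=1$ gives
\[
\int_D\int_{\partial X}\min\{P(x,y),\nu(y)\}\,dy\,dx\le\int_{D^*}\int_{\partial X}\min\{P(x,y),\overline\nu\}\,dy\,dx
\]
for every nonnegative $\nu\in L^1(\partial X)$.
\end{example}

\section{Proof of Theorem \ref{thm:Riesz}}\label{sec:Riesz}

Subsection \ref{subsec:Euclid} rewrites Fact \ref{fact:RS} in a form which is bilinear in the measures of the sets. Subsection \ref{subsec:slice} integrates this form over horospheres. The outcome depends on an auxiliary function, which is chosen in Subsection \ref{subsec:potential}. We average over $K$ in Subsection \ref{subsec:average} and conclude in Subsection \ref{subsec:completion}. We write $a_+:=\max\{a,0\}$.

\subsection{A bilinear form of the Riesz--Sobolev inequality}\label{subsec:Euclid}

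For $0\le\theta\le\pi$ let
\[
\kappa(\theta):=\int_0^\theta\sin^mt\,dt\Big/\int_0^\pi\sin^mt\,dt .
\]
This is the proportion of the unit ball of $\R^m$ on which the first coordinate exceeds $\cos\theta$. Since $\kappa$ is strictly increasing and $\kappa(\pi-\theta)=1-\kappa(\theta)$, the formula
\[
w(\kappa(\theta),\kappa(\theta')):=\kappa(\pi-\theta-\theta')\qquad(\theta,\theta'\ge0,\ \theta+\theta'\le\pi)
\]
defines a continuous function $w$ on the triangle
\[
\Sigma:=\{(\alpha,\beta)\mid\alpha,\beta\ge0,\ \alpha+\beta\le1\},
\]
and $w(1,0)=w(0,1)=0$.

For $\rho_1,\rho_2,\rho_3>0$, let $a_i$ be the volume of a ball of radius $\rho_i$ in $\R^m$. Let $\theta_i$ be the angle opposite to the side $\rho_i$ in the plane triangle with sides $\rho_1,\rho_2,\rho_3$. In the degenerate case, where some $\rho_i$ is at least the sum of the other two, we set $\theta_i=\pi$ and let the other two angles be $0$. The angles are continuous functions of $(\rho_1,\rho_2,\rho_3)$ with sum $\pi$. In the nondegenerate case the law of sines says that
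\begin{equation}\label{eq:sines}
\kappa'(\theta_1)/a_1=\kappa'(\theta_2)/a_2=\kappa'(\theta_3)/a_3 .
\end{equation}
Let $\ell(\rho_1,\rho_2,\rho_3)$ be the volume of the intersection of two balls in $\R^m$ with radii $\rho_1,\rho_2$ whose centers are at distance $\rho_3$.

\begin{lemma}\label{lem:Euclid}
\begin{enumerate}
\item One has $\ell(\rho_1,\rho_2,\rho_3)=\kappa(\theta_2)a_1+\kappa(\theta_1)a_2$.
\item One has
\[
\int_{|b|<\rho_3}\bigl(\ell(\rho_1,\rho_2,|b|)-\ell(\rho_1,\rho_2,\rho_3)\bigr)db=\kappa(\theta_3)a_1a_2 .
\]
\item For $(\alpha,\beta)\in\Sigma$ and bounded Borel sets $E,D\subset\R^m$,
\[
\int_{\R^m}\bigl(|(E+b)\cap D|-\alpha|E|-\beta|D|\bigr)_+db\le w(\alpha,\beta)\,|E|\,|D| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the degenerate case the balls are disjoint or nested, and the formula is clear. Otherwise their radical hyperplane lies at signed distances $\rho_1\cos\theta_2$ and $\rho_2\cos\theta_1$ from the centers. It cuts the intersection into two caps with volumes $\kappa(\theta_2)a_1$ and $\kappa(\theta_1)a_2$.

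(2) Put $W:=\int_{|b|<\rho_3}\ell(\rho_1,\rho_2,|b|)\,db$ and
\[
Z(\theta_1',\theta_2',\theta_3'):=\kappa(\theta_1')a_2a_3+\kappa(\theta_2')a_1a_3+\kappa(\theta_3')a_1a_2 .
\]
By (1), we must show that $W=Z(\theta_1,\theta_2,\theta_3)$. Both sides are continuous in $a_3$ and tend to $0$ as $a_3\to0$. We differentiate in $a_3$ at a point with $\rho_3\ne|\rho_1\pm\rho_2|$. The terms containing derivatives of the angles vanish in the degenerate case, and otherwise they cancel by \eqref{eq:sines} and $\sum\theta_i=\pi$. So both derivatives equal $\ell(\rho_1,\rho_2,\rho_3)$, and the claim follows.

(3) We first show that $Z\ge W$ on the simplex $\{\theta_i'\ge0,\ \sum\theta_i'=\pi\}$. On its boundary one angle vanishes, so $Z$ is a convex combination of two of the products $a_ia_j$. Each of these products is at least $W$. At an interior minimum point, $\sin\theta_i'/\rho_i$ is independent of $i$. Then the $\theta_i'$ are the angles of a triangle with sides $\rho_i$, and $Z=W$ by (2).

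Now let $A$ be the bounded set on which the integrand in (3) is positive. We may assume that $a_1:=|E|$, $a_2:=|D|$ and $a_3:=|A|$ are positive. Fact \ref{fact:RS} and the inequality $W\le Z$ give
\[
\int_A|(E+b)\cap D|\,db\le W\le\beta a_2a_3+\alpha a_1a_3+w(\alpha,\beta)a_1a_2 ,
\]
which is the assertion.
\end{proof}

\subsection{Slicing by horospheres}\label{subsec:slice}

We realize $X$ as the upper half-space and denote its point $(e^t\eta,e^t)$ by $(\eta,t)\in\R^m\times\R$, with $o=(0,0)$. In these coordinates the volume is $d\eta\,dt$, and
\begin{equation}\label{eq:coordinates}
\cosh\dist(o,(\eta,t))=\cosh t+\tfrac12e^t|\eta|^2,\qquad P((\eta,t),\infty)=e^{mt}.
\end{equation}
The Iwasawa subgroup $AN$ fixing $\infty$ consists of the elements $s_{b,\tau}$, with $b\in\R^m$ and $\tau\in\R$, which dilate the half-space by $e^\tau$ and then translate it by $b$. Thus
\[
s_{b,\tau}(\eta,t)=(\eta+e^{-t-\tau}b,\ t+\tau).
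\]
Each $g\in G$ is uniquely a product $ks_{b,\tau}$ with $k\in K$, and then $g^{-1}o=(-b,-\tau)$. Since $g\mapsto g^{-1}o$ preserves measure, we have
\begin{equation}\label{eq:Haar}
dg=dk\,db\,d\tau,
\end{equation}
where $dk$ is the Haar probability measure of $K$.

For a Borel set $E\subset X$ let $E_t:=\{\eta\mid(\eta,t)\in E\}$. Then
\begin{equation}\label{eq:overlap}
|s_{b,\tau}E\cap D|=\int_\R|(E_{t-\tau}+e^{-t}b)\cap D_t|\,dt .
\end{equation}
For a bounded Borel set $D$, let
\[
h_D(v):=\min\{h>0\mid|D\cap\{P(\cdot,\infty)\le h\}|\ge v\}\qquad(0<v\le|D|)
\]
be the nondecreasing rearrangement of $P(\cdot,\infty)$ on $D$. It is a bounded function.

\begin{definition}
Let $M_1,M_2>0$ and $Q:=[0,M_1]\times[0,M_2]$. A \emph{potential} is a Lipschitz function $L\colon Q\to\R$ with $\nabla L\in\Sigma$ almost everywhere. Its \emph{height} is $L(M_1,M_2)-L(0,0)$, and its \emph{weight} is the function
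\[
\Lambda(v):=\int_0^{M_1}w(\nabla L(u,v))\,du ,
\]
defined for almost every $v\in[0,M_2]$.
\end{definition}

\begin{lemma}\label{lem:slice}
Let $L$ be a potential with height $c$ and weight $\Lambda$. For bounded Borel sets $E,D\subset X$ with $|E|=M_1$ and $|D|=M_2$,
\[
\int_\R\int_{\R^m}\bigl(|s_{b,\tau}E\cap D|-c\bigr)_+db\,d\tau\le\int_0^{M_2}\Lambda(v)h_D(v)\,dv .
\]
\end{lemma}

\begin{proof}
Assume first that $L$ is smooth. Put $U(t):=\int_{-\infty}^t|E_s|\,ds$ and $V(t):=\int_{-\infty}^t|D_s|\,ds$. For each $\tau$, the Lipschitz curve $t\mapsto(U(t-\tau),V(t))$ joins $(0,0)$ to $(M_1,M_2)$. Hence
\[
c=\int_\R\bigl(L_u\,|E_{t-\tau}|+L_v\,|D_t|\bigr)dt,
\]
where the partial derivatives are evaluated on this curve. By \eqref{eq:overlap},
\[
\bigl(|s_{b,\tau}E\cap D|-c\bigr)_+\le\int_\R\bigl(|(E_{t-\tau}+e^{-t}b)\cap D_t|-L_u|E_{t-\tau}|-L_v|D_t|\bigr)_+dt .
\]
By Lemma \ref{lem:Euclid} (3), the integral of the right side over $b$ is at most
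\[
\int_\R e^{mt}\,w\bigl(\nabla L(U(t-\tau),V(t))\bigr)\,U'(t-\tau)V'(t)\,dt .
\]
Integrating over $\tau$ gives $\int e^{mt}\Lambda(V(t))V'(t)\,dt=\int\Lambda h_D\,dv$, as required.

For a general $L$, let $z_0$ be the center of $Q$. For $\lambda>1$ the function $\lambda L(z_0+(z-z_0)/\lambda)$ is defined on a neighborhood of $Q$, and we mollify it. Since $\Sigma$ is convex, this produces smooth potentials $L_j$ with $L_j\to L$ uniformly and $\nabla L_j\to\nabla L$ in $L^1(Q)$. The right sides converge because $w$ is continuous and $h_D$ is bounded. Fatou's lemma applies to the left sides.
\end{proof}

\subsection{The potential of two balls}\label{subsec:potential}

We now construct a potential for which Lemma \ref{lem:slice} loses nothing when $E$ and $D$ are balls. Geometrically, it measures the part of the intersection of two balls that lies below a horosphere.

\begin{lemma}\label{lem:potential}
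Let $r_1,r_2>0$ and $|r_1-r_2|<R<r_1+r_2$. Put $B_i:=B(r_i)$ and $M_i:=|B_i|$, and let $c$ be the common value of $|gB_1\cap B_2|$ for $r(g)=R$. There is a potential of height $c$ whose weight $\Lambda$ is nonincreasing and satisfies
\begin{equation}\label{eq:exact}
\int_0^{M_2}\Lambda(v)h_{B_2}(v)\,dv=\int_{r(g)<R}\bigl(|gB_1\cap B_2|-c\bigr)dg .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: three radii.}
Let $|t_1|<r_1$ and $|t_2|<r_2$, and put $z_i:=e^{-t_i}$ and $\tau:=t_2-t_1$. By \eqref{eq:coordinates}, the slice $(B_i)_{t_i}$ is a ball about $0$ whose radius $\rho_i$ is given by
\begin{equation}\label{eq:rho12}
\rho_i^2=2z_i\cosh r_i-1-z_i^2\qquad(i=1,2).
\end{equation}
Similarly, $r(s_{b,\tau})<R$ holds if and only if $|\tau|<R$ and $e^{-t_2}|b|<\rho_3$, where
\begin{equation}\label{eq:rho3}
\rho_3^2=2z_1z_2\cosh R-z_1^2-z_2^2 .
\end{equation}
All three radii are positive on the open convex hexagon
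\[
H:=\{(t_1,t_2)\mid|t_1|<r_1,\ |t_2|<r_2,\ |t_2-t_1|<R\}.
\]
On $H$ we use the notation $a_i$, $\theta_i$ of Subsection \ref{subsec:Euclid}. For $i=1,2$, the volume $a_i$ depends only on $t_i$. By \eqref{eq:overlap} and the definition of $c$,
\begin{equation}\label{eq:diagonal}
\int_{H\cap\{t_2-t_1=\tau\}}\ell(\rho_1,\rho_2,\rho_3)\,dt_2=c\qquad(|\tau|<R).
\end{equation}

Define $\psi_1,\psi_2,\Theta\in(0,\pi)$ by
\[
e^{t_i}=\cosh r_i-\sinh r_i\cos\psi_i,\qquad\cosh R=\cosh r_1\cosh r_2-\sinh r_1\sinh r_2\cos\Theta .
\]
Then $\rho_i=z_i\sinh r_i\sin\psi_i$ and $dt_i=\rho_i\,d\psi_i$ for $i=1,2$. From \eqref{eq:rho12} and \eqref{eq:rho3} we get
\[
\frac{\rho_1^2+\rho_2^2-\rho_3^2}{2z_1z_2}=\cosh r_1\cosh r_2-\cosh R-(e^{t_1}-\cosh r_1)(e^{t_2}-\cosh r_2),
\]
and therefore
\begin{equation}\label{eq:cosine}
\frac{\rho_1^2+\rho_2^2-\rho_3^2}{2\rho_1\rho_2}=\frac{\cos\Theta-\cos\psi_1\cos\psi_2}{\sin\psi_1\sin\psi_2}.
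\end{equation}
On $H$, the truncation of \eqref{eq:cosine} to $[-1,1]$ equals $\cos\theta_3$. If $|\tau|\ge R$, then the expression \eqref{eq:rho3} is nonpositive, so \eqref{eq:cosine} is at least $1$. We put $\theta_3:=0$ in that case, and the description of $\cos\theta_3$ remains valid.

\emph{Step 2: a closed form.}
We claim that the continuous $1$-form
\[
\omega:=\kappa(\theta_2)a_1\,dt_1+\kappa(\theta_1)a_2\,dt_2
\]
is exact on $H$. Where the absolute value of \eqref{eq:cosine} exceeds $1$, the angles are locally constant and $d\omega=0$. Where it is less than $1$, the triangle is nondegenerate and $\kappa'(\theta_2)a_1=\kappa'(\theta_1)a_2$ by \eqref{eq:sines}. There $d\omega=0$ is equivalent to
\begin{equation}\label{eq:closed}
\partial\theta_2/\partial t_2=\partial\theta_1/\partial t_1 .
\end{equation}
Write $\partial:=\partial/\partial t_2$. By \eqref{eq:rho12} and \eqref{eq:rho3},
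\[
\partial(\rho_1^2)=0,\qquad\partial(\rho_2^2)=z_2^2-1-\rho_2^2,\qquad\partial(\rho_3^2)=z_2^2-z_1^2-\rho_3^2 .
\]
Let $S=\frac12\rho_1\rho_3\sin\theta_2$ be the area of the triangle. Differentiating $\cos\theta_2=(\rho_1^2+\rho_3^2-\rho_2^2)/(2\rho_1\rho_3)$, we find
\begin{align*}
8S\rho_3^2\,\partial\theta_2&=2\rho_3^2\,\partial(\rho_2^2)-(\rho_2^2+\rho_3^2-\rho_1^2)\,\partial(\rho_3^2)\\
&=\rho_3^2\,(z_1^2+z_2^2-2+\rho_3^2-\rho_1^2-\rho_2^2)-(\rho_2^2-\rho_1^2)(z_2^2-z_1^2).
\end{align*}
The last expression, as well as $S$ and $\rho_3$, is unchanged when the indices $1$ and $2$ are exchanged. This proves \eqref{eq:closed}.

The remaining points of $H$ satisfy $\cos(\psi_1\pm\psi_2)=\cos\Theta$, so they lie on finitely many lines in the coordinates $(\psi_1,\psi_2)$. These lines cut any small coordinate rectangle into convex polygons. By Green's theorem and the continuity of $\omega$, the integral of $\omega$ around each polygon vanishes. Hence $\omega$ is locally exact. As $H$ is convex, $\omega=dL$ for a $C^1$ function $L$ on $H$.

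\emph{Step 3: boundary values.}
The two partial derivatives of $L$ are nonnegative, and by Lemma \ref{lem:Euclid} (1),
\begin{equation}\label{eq:sum}
\frac{\partial L}{\partial t_1}+\frac{\partial L}{\partial t_2}=\ell(\rho_1,\rho_2,\rho_3)\le\min\{a_1,a_2\}.
\end{equation}
So $L$ is Lipschitz and extends to $\overline H$. Since $a_i\to0$ as $t_i\to\pm r_i$, it is constant on each of the four sides $t_i=\pm r_i$. The two sides $t_i=-r_i$ meet at a vertex, and we normalize $L$ to vanish on them. By \eqref{eq:diagonal} and \eqref{eq:sum}, $L=c$ on the two sides $t_i=r_i$.

From now on we identify $[-r_1,r_1]\times[-r_2,r_2]$ with $Q$ by
\[
u:=\int_{-r_1}^{t_1}a_1\,dt,\qquad v:=\int_{-r_2}^{t_2}a_2\,dt .
\]
In these coordinates we have on $H$
\begin{equation}\label{eq:gradient}
\nabla L=(\kappa(\theta_2),\kappa(\theta_1))\in\Sigma,\qquad w(\nabla L)=\kappa(\theta_3).
\end{equation}

\emph{Step 4: extension to $Q$.}
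Consider the side $t_2-t_1=R$ of $H$. There $\rho_3=0$, so passing to the limit in \eqref{eq:sum} shows that $L$ has derivative $\min\{a_1,a_2\}$ along this side. The side starts at a point with $\rho_1=0<\rho_2$ and ends at a point with $\rho_2=0<\rho_1$. Along it $z_2=e^{-R}z_1$, so $(\rho_2^2-\rho_1^2)/z_1$ is an affine function of $z_1$. Hence $a_2-a_1$ changes sign at exactly one point $(u_0,v_0)$. Before this point $L=u$. After it $L=u_0+v-v_0\le u$.

On the corner $\{t_2-t_1\ge R\}$ of $Q$ we define
\[
L:=\begin{cases}u&\text{if }u\le u_0,\\ \min\{u,\ u_0+v-v_0\}&\text{if }u\ge u_0.\end{cases}
\]
This agrees with the values on the side. It is continuous, because $v\ge v_0$ at the points of the corner with $u=u_0$. Its gradient is $(1,0)$ or $(0,1)$ almost everywhere. The corner $\{t_1-t_2\ge R\}$ is treated in the same way, with the indices exchanged.

The extended function is continuous on $Q$, and it is $1$-Lipschitz on each horizontal and each vertical segment. It is therefore a potential of height $c$. Since $w(1,0)=w(0,1)=0$, the identity $w(\nabla L)=\kappa(\theta_3)$ in \eqref{eq:gradient} holds almost everywhere on $Q$.

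\emph{Step 5: monotonicity of the weight.}
The measure $du=a_1\,dt_1$ is a constant multiple of $\rho_1^{m+1}d\psi_1$. Hence, up to a positive constant factor, $\Lambda(v)$ equals
\[
\int_0^\pi\int_0^{\theta_3}(\cosh r_1-\sinh r_1\cos\psi_1)^{-m-1}\,\sin^{m+1}\psi_1\,\sin^m\theta\,d\theta\,d\psi_1 .
\]
By \eqref{eq:cosine}, for $0<\theta<\pi$ the condition $\theta<\theta_3$ is equivalent to
\[
\cos\psi_1\cos\psi_2+\sin\psi_1\sin\psi_2\cos\theta>\cos\Theta .
\]
We regard $\psi_1$ and $\theta$ as the first two polar angles on the sphere $S^{m+2}$, whose surface measure has the density $\sin^{m+1}\psi_1\sin^m\theta$. The condition then describes a cap of radius $\Theta$ whose center is at distance $\psi_2$ from the north pole. Thus $\Lambda(v)$ is the integral over this cap of a fixed positive decreasing function of the distance from the north pole. Such a function is a superposition of indicator functions of polar caps, and the measure of the intersection of two caps is nonincreasing in the distance between their centers. Since $\psi_2$ increases with $v$, the weight $\Lambda$ is nonincreasing.

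\emph{Step 6: proof of \eqref{eq:exact}.}
By \eqref{eq:Haar}, \eqref{eq:overlap} and \eqref{eq:diagonal}, the right side of \eqref{eq:exact} equals
\[
\int_H\int_{e^{-t_2}|b|<\rho_3}\bigl(\ell(\rho_1,\rho_2,e^{-t_2}|b|)-\ell(\rho_1,\rho_2,\rho_3)\bigr)db\,dt_1\,dt_2 .
\]
By Lemma \ref{lem:Euclid} (2), this is $\int_He^{mt_2}\kappa(\theta_3)a_1a_2\,dt_1dt_2$. Since $h_{B_2}(v)=e^{mt_2}$, it is the left side of \eqref{eq:exact}.
\end{proof}

\subsection{Averaging over the maximal compact subgroup}\label{subsec:average}

The function $h_D$ depends on the choice of the boundary point $\infty$. After averaging over this choice, it can be compared with $h_{D^*}$.

\begin{lemma}\label{lem:average}
Let $D\subset X$ be a bounded Borel set of measure $M>0$, and let $\Lambda\ge0$ be nonincreasing on $(0,M)$. Then
\[
\int_K\int_0^M\Lambda(v)h_{k^{-1}D}(v)\,dv\,dk\le\int_0^M\Lambda(v)h_{D^*}(v)\,dv .
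\]
\end{lemma}

\begin{proof}
By superposition we may take $\Lambda=1_{(0,v_0)}$ with $0<v_0\le M$. Let $y=k\infty$. Since $P(k^{-1}x,\infty)=P(x,y)$, the function $h:=h_{k^{-1}D}$ is the nondecreasing rearrangement of $P(\cdot,y)$ on $D$. Hence, for every $s\ge0$,
\begin{equation}\label{eq:bathtub}
\int_D\min\{P(x,y),s\}\,dx=\int_0^M\min\{h,s\}\,dv\le\int_0^{v_0}h\,dv+(M-v_0)s,
\end{equation}
with equality for $s=h(v_0)$. Put $\nu(y):=h(v_0)$, a bounded measurable function on $\partial X$. By the case of equality and Example \ref{ex:one-sided},
\begin{align*}
\int_K\int_0^{v_0}h_{k^{-1}D}\,dv\,dk&=\int_{\partial X}\int_D\min\{P(x,y),\nu(y)\}\,dx\,dy-(M-v_0)\overline\nu\\
&\le\int_{\partial X}\int_{D^*}\min\{P(x,y),\overline\nu\}\,dx\,dy-(M-v_0)\overline\nu .
\end{align*}
By \eqref{eq:bathtub} for the $K$-invariant set $D^*$, the last expression is at most $\int_0^{v_0}h_{D^*}\,dv$.
\end{proof}

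\subsection{Completion of the proof}\label{subsec:completion}

\begin{proof}[Proof of Theorem \ref{thm:Riesz}]
By the layer cake formula and monotone convergence, it is enough to prove
\[
T(A,E,D)\le T(A^*,E^*,D^*)
\]
for bounded Borel sets of positive measure. Let $R$, $r_1$ and $r_2$ be the radii of $A^*$, $E^*$ and $D^*$. If $R\le|r_1-r_2|$, the right side is $|A|\min\{|E|,|D|\}$. If $R\ge r_1+r_2$, it is $|E||D|=T(G,E,D)$. In both cases the inequality is clear.

In the remaining case take $c$ and $\Lambda$ from Lemma \ref{lem:potential}. We apply \eqref{eq:Haar}, Lemma \ref{lem:slice}, Lemma \ref{lem:average} and \eqref{eq:exact} in this order:
\begin{align*}
T(A,E,D)-c|A|&\le\int_G\bigl(|gE\cap D|-c\bigr)_+dg\\
&=\int_K\int_\R\int_{\R^m}\bigl(|s_{b,\tau}E\cap k^{-1}D|-c\bigr)_+db\,d\tau\,dk\\
&\le\int_K\int_0^{|D|}\Lambda\,h_{k^{-1}D}\,dv\,dk\\
&\le\int_0^{|D|}\Lambda\,h_{D^*}\,dv=T(A^*,E^*,D^*)-c|A^*| .
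\end{align*}
Since $|A|=|A^*|$, the theorem follows.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:norm}}\label{sec:main}

We fix $1<p<\infty$. Subsection \ref{subsec:Herz} proves Theorem \ref{thm:norm}. The value of the constant is obtained in Subsection \ref{subsec:value}, and the extremal kernels in Subsection \ref{subsec:extremal}.

\subsection{Matrix coefficients on the boundary}\label{subsec:Herz}

For probability densities $\mu,\nu$ on $\partial X$ put
\[
F_{\mu,\nu}(g):=\int_{\partial X}(g\mu)^{1/p}\nu^{1/p'}dy .
\]
Then $0\le F_{\mu,\nu}\le1$ and $F_{1,1}=\Xi_p$.

\begin{lemma}\label{lem:coefficient}
Let $\mu,\nu$ be probability densities on $\partial X$.
\begin{enumerate}
\item One has $\int_G\phi F_{\mu,\nu}\le\int_G\phi^*\,\Xi_p$ for every measurable $\phi\ge0$.
\item One has $\int_G(F_{\mu,\nu}-c)_+\le\int_G(\Xi_p-c)_+$ for every $c\ge0$.
\end{enumerate}
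\end{lemma}

\begin{proof}
Let $A\subset G$ have finite measure. By Theorem \ref{thm:Riesz} and Lemma \ref{lem:limit} (1), we have $T_\partial(A,\mu,t\nu)\le T_\partial(A^*,1,t)$ for all $t>0$. We integrate in $t$ using the identity
\[
a^{1/p}b^{1/p'}=\frac1{pp'}\int_0^\infty\min\{a,tb\}\,t^{1/p-2}\,dt\qquad(a,b\ge0),
\]
and obtain $\int_AF_{\mu,\nu}\le\int_{A^*}\Xi_p$. The layer cake formula now gives (1). We also get $\int_A(F_{\mu,\nu}-c)\le\int_G(\Xi_p-c)_+$, and the supremum over $A$ gives (2).
\end{proof}

The next lemma is Herz's majorization principle \cite{Her70,Cow97}. We include the short proof.

\begin{lemma}\label{lem:Herz}
For every measurable $\phi\ge0$ on $G$,
\[
\int_G\phi\,\Xi_p\le C_p(\phi)\le\sup_{\mu,\nu}\int_G\phi F_{\mu,\nu}.
\]
\end{lemma}

\begin{proof}
By duality, $C_p(\phi)$ is the supremum of $\int\phi I$, where
\[
I(g):=\int_G\phi_2(g^{-1}g')\phi_3(g')\,dg',\qquad\phi_2,\phi_3\ge0,\quad\|\phi_2\|_p=\|\phi_3\|_{p'}=1 .
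\]
Let $K_\infty$ be the stabilizer of $\infty$ in $K$. For integrable $f\ge0$ on $G$, it follows from \eqref{eq:Haar} that the image of $f\,dg$ under $g\mapsto g\infty$ has the density
\[
f^\flat(k\infty)=\int_{K_\infty}\int_\R\int_{\R^m}f(kk's_{b,\tau})\,db\,d\tau\,dk' .
\]
Put $\mu:=(\phi_2^p)^\flat$ and $\nu:=(\phi_3^{p'})^\flat$. Then $(\phi_2(g^{-1}\cdot)^p)^\flat=g\mu$, and H\"older's inequality for the last integral gives $I\le F_{\mu,\nu}$. This is the upper bound.

For the lower bound, let $\phi_2^p=\phi_3^{p'}$ be a multiple of $e^{-(m+\varepsilon)r(\cdot)}$. In the notation of \eqref{eq:Busemann}, $I(g)$ is the mean of $e^{(m+\varepsilon)(r-\tilde r)/p}$ for the probability measure proportional to $e^{-(m+\varepsilon)r}\sinh^mr\,dr\,dy$. This measure escapes to infinity as $\varepsilon\to0$, and $|r-\tilde r|\le r(g)$. Hence $I(g)\to\Xi_p(g)$, and Fatou's lemma finishes the proof.
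\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Lemmas \ref{lem:Herz} and \ref{lem:coefficient} (1) show that both $C_p(\phi)$ and $C_p(\phi^*)$ are at most $\int\phi^*\Xi_p$. The lower bound of Lemma \ref{lem:Herz} gives equality for $\phi^*$.
\end{proof}

\subsection{The value of the constant}\label{subsec:value}

We recall the standard behavior of $\Xi_p$ at infinity.

\begin{lemma}\label{lem:asymptotic}
One has $\Xi_p=\Xi_{p'}$ and $e^{-mr(g)/2}\le\Xi_2(g)\le\Xi_p(g)$. If $1<p<2$, then, as $r(g)\to\infty$, the function $e^{mr(g)/p'}\Xi_p(g)$ increases to
\[
c_p:=\frac{\Gamma(m)\,\Gamma(m/p-m/2)}{\Gamma(m/2)\,\Gamma(m/p)} .
\]
\end{lemma}

\begin{proof}
The substitution $y\mapsto gy$ gives $\Xi_p(g)=\Xi_{p'}(g^{-1})$, and $r(g^{-1})=r(g)$. The bounds for $\Xi_2$ follow from $P\ge e^{-mr}$ and from the Cauchy--Schwarz inequality $\Xi_2^2\le\Xi_p\Xi_{p'}$. With $s:=\sin^2(\psi/2)$ we have
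\[
e^{mr/p'}P^{1/p'}=\bigl(s+e^{-2r}(1-s)\bigr)^{-m/p'},
\]
which increases to $s^{-m/p'}$. Under $dy$, the variable $s$ has the beta distribution with parameters $(m/2,m/2)$, so the mean of this limit is $c_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
By Lemma \ref{lem:Herz}, Theorem \ref{thm:norm} and H\"older's inequality,
\[
\int_G\phi\,\Xi_p\le C_p(\phi)\le\|\Xi_p\|_{q'}\|\phi\|_q .
\]
The supremum over $\|\phi\|_q=1$ gives $Y(q,p,p;G)=\|\Xi_p\|_{q'}$. The other two equalities follow from \eqref{eq:symmetry}. By Lemma \ref{lem:asymptotic} and \eqref{eq:volume}, $\Xi_p\in L^{q'}(G)$ if and only if $q'>\max\{p,p'\}$.
\end{proof}

\subsection{The extremal kernels}\label{subsec:extremal}

To treat equality, we compare the measures of the sets on which $F_{\mu,\nu}$ and $\Xi_p$ are close to $1$.

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
For $\phi=\Xi_p^{q'-1}$ the two bounds in the preceding proof coincide, and $C_p$ is invariant under left and right translations. This proves the sufficiency. Conversely, suppose that $\phi\ge0$, $\|\phi\|_q=1$ and $C_p(\phi)=\|\Xi_p\|_{q'}$.

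\emph{Step 1: the supremum in Lemma \ref{lem:Herz} is attained.}
The formula $\pi_p(g)f(y):=P(go,y)^{1/p}f(g^{-1}y)$ defines a strongly continuous isometric representation on $L^p(\partial X)$, and $F_{\mu,\nu}(g)=\langle\pi_p(g)\mu^{1/p},\nu^{1/p'}\rangle$. By Lemma \ref{lem:coefficient} (1), we have $\|\pi_p(\chi)\|\le\|\Xi_p\|_{q'}\|\chi\|_q$ for $\chi\in L^q(G)$. If $\chi\in C_c(G)$, then by \eqref{eq:Haar},
\[
\pi_p(\chi)f(k\infty)=\int_Kf(k'\infty)\int_\R\int_{\R^m}\chi(ks_{b,\tau}^{-1}k'^{-1})\,e^{-m\tau/p}\,db\,d\tau\,dk' ,
\]
so $\pi_p(\chi)$ has a continuous kernel. By approximation, $\pi_p(\phi)$ is compact. Taking weak limits of $\mu^{1/p}$ and $\nu^{1/p'}$ along a maximizing sequence, we find probability densities $\mu,\nu$ such that $F:=F_{\mu,\nu}$ satisfies $\int\phi F=\|\Xi_p\|_{q'}$.

\emph{Step 2: $F$ is close to $1$ on a large set.}
We have $t^{q'}=q'(q'-1)\int_0^\infty(t-c)_+c^{q'-2}dc$, so Lemma \ref{lem:coefficient} (2) gives $\|F\|_{q'}\le\|\Xi_p\|_{q'}$. By Step 1, equality holds here and in H\"older's inequality for $\int\phi F$. Thus $\phi$ is a multiple of $F^{q'-1}$, and equality holds in Lemma \ref{lem:coefficient} (2) for all $c>0$. As a function on $X$, $\Xi_p$ is smooth and takes its maximum $1$ at $o$. Hence there is $\delta>0$ such that, for small $\varepsilon>0$,
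\begin{equation}\label{eq:large}
|\{F>1-\varepsilon\}|\ge\frac1\varepsilon\int_G(F-1+\varepsilon)_+=\frac1\varepsilon\int_G(\Xi_p-1+\varepsilon)_+\ge\delta\varepsilon^{n/2}.
\end{equation}
The function $F$ is continuous. It vanishes at infinity, because it is a uniform limit of coefficients of bounded functions, and these are dominated by multiples of $\Xi_p$. So $F$ takes the value $1$. After a left translation we may assume that $F(e)=1$, which means $\nu=\mu$. Then $K':=\{g\mid g\mu=\mu\}=\{F=1\}$ is a compact subgroup, and $F$ is a function on $G/K'$.

\emph{Step 3: $K'$ is a maximal compact subgroup.}
The weighted AM--GM inequality gives
\[
\frac ap+\frac b{p'}-a^{1/p}b^{1/p'}\ge\min\Bigl\{\frac1p,\frac1{p'}\Bigr\}(\sqrt a-\sqrt b)^2\qquad(a,b\ge0).
\]
Consequently, with $C$ depending only on $p$,
\begin{equation}\label{eq:Hellinger}
\|g\mu-\mu\|_1\le2\|\sqrt{g\mu}-\sqrt\mu\|_2\le C\sqrt{1-F(g)} .
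\end{equation}
For $f\in C^\infty(\partial X)$, the function $\Psi_f(g):=\int f(gy)\mu(y)\,dy$ is smooth on $G/K'$. Suppose that an element $Z$ of the Lie algebra of $G$ annihilates every $\Psi_f$ at $e$. Applying this to $f\circ\exp(tZ)$ shows that $\Psi_f(\exp tZ)$ is constant in $t$, so $\exp(tZ)\in K'$. Therefore finitely many of the $\Psi_f$ define an immersion of $G/K'$ near $eK'$.

The sets $\{F>1-\varepsilon\}\subset G/K'$ shrink to $eK'$ as $\varepsilon\to0$. By \eqref{eq:Hellinger} and the immersion, they lie within distance $O(\sqrt\varepsilon)$ of this point. Their measure is thus $O(\varepsilon^{\dim(G/K')/2})$, and \eqref{eq:large} forces $\dim(G/K')\le n$.

The compact group $K'$ fixes a point $g_0o\in X$. The stabilizer $g_0Kg_0^{-1}$ of this point is connected and has codimension $n$, so it equals $K'$. It acts transitively on $\partial X$, and hence $\mu=P(g_0o,\cdot)$. We conclude that $F(g)=\Xi_p(g_0^{-1}gg_0)$, so $\phi$ has the stated form.
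\end{proof}

\section{Proof of Corollaries \ref{cor:endpoint} and \ref{cor:tempered}}\label{sec:cor}

Both corollaries come from Theorem \ref{thm:norm} applied to indicator functions.

\begin{proof}[Proof of Corollary \ref{cor:endpoint}]
By Lemma \ref{lem:asymptotic} and \eqref{eq:volume},
\[
\Xi_p(g)\le c_p\gamma^{1/p'}|B(r(g))|^{-1/p'},
\]
and the ratio of the two sides tends to $1$ as $r(g)\to\infty$. Hence Theorem \ref{thm:norm} gives
\[
C_p(1_A)\le C_p(1_{A^*})\le c_p\gamma^{1/p'}\int_0^{|A|}t^{-1/p'}dt=c_p\gamma^{1/p'}\|1_A\|_{p,1}.
\]
The stated inequality follows by writing $|\phi_1|=\int_0^\infty1_{\{|\phi_1|>t\}}\,dt$. The ratio of $C_p(1_{A^*})$ to the right side tends to $1$ as $|A|\to\infty$, so the constant is optimal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tempered}]
Put $F(g):=|\langle\pi(g)\xi_1,\xi_2\rangle|$, and let $A\subset G$ have finite measure. Choose $\chi$ with $|\chi|=1_A$ and $\int_AF=\langle\pi(\chi)\xi_1,\xi_2\rangle$. Since $\pi$ is tempered, $\|\pi(\chi)\|$ is at most the norm of convolution by $\chi$ on $L^2(G)$, which is at most $C_2(1_A)$. By Theorem \ref{thm:norm}, $\int_AF\le\int_{A^*}\Xi_2$. As in Lemma \ref{lem:coefficient} (2), it follows that $\int(F-c)_+\le\int(\Xi_2-c)_+$ for all $c\ge0$. The function $\Phi$ is an integral of the functions $t\mapsto(t-c)_+$ against a positive measure on $[0,\infty)$, which proves the inequality. Finally, the quasi-regular representation $\pi_2$ is tempered because the stabilizer of $\infty$ is amenable, and $\langle\pi_2(g)1,1\rangle=\Xi_2(g)$.
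\end{proof}

\end{document}
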